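\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb Z}
\newcommand{\la}{\lambda}
\newcommand{\al}{\alpha}
\newcommand{\ep}{\varepsilon}
\newcommand{\mf}{\mathfrak}
\newcommand{\HH}{\mathcal H}
\newcommand{\pair}[2]{\langle #1,#2^\vee\rangle}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\ch}{ch}

\begin{document}

\title[Kostant's formula in every characteristic]
{Kostant's homology formula for restricted Lie algebras in every characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The restricted homology of the nilradical of a Borel subalgebra with coefficients
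in a Weyl module is determined for every reductive group, every dominant weight
and every prime $p$. The answer is a sum over the Weyl group, of the kind that
occurs in the metaplectic Casselman--Shalika formula. As an application, we obtain
homology formulas for the simple $GL_N$-modules attached modulo $p$ to
unitarizable highest weights.
\end{abstract}

\maketitle

\section{Introduction}

Kostant's theorem \cite{Ko} expresses the $\mf u$-homology of a finite-dimensional
irreducible module as a sum over the Weyl group, graded by length. Enright \cite{E}
found a formula of the same shape for unitarizable highest weight modules, whose
infinitesimal characters may be singular. Huang, Lam and To \cite{HLT} explained
this resemblance for classical Hermitian pairs by deriving Enright's formula from
Kostant's through super duality. It is natural to ask how far formulas of this
shape extend.

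In characteristic $p$ the difficulty caused by singular weights is much greater.
Weights are linked by the affine Weyl group, and all of them are singular when $p$
is less than the Coxeter number. Let $U$ be a maximal unipotent subgroup of a
reductive group $G$. The homology of the restricted Lie algebra
$\mf u=\operatorname{Lie}U$ is that of the Frobenius kernel $U_1$. For $p$ greater
than the Coxeter number and highest weights in the lowest alcove, it was computed by
Friedlander and Parshall \cite{FP} and by Drupieski, Nakano and Ngo \cite{DNN}.
Further results exist in low degrees (cf.\ \cite{BNP}) and, for large $p$, for the
Frobenius kernel of $G$ \cite{AJ,KLT,AR}. In characteristic zero, Sawin and
Whitehead \cite{SW} used multiple Dirichlet series to find a Weyl group symmetry in
the cohomology, with trivial coefficients, of the nilpotent part of the small
quantum group.

We know of no earlier formula for arbitrary highest weights, even for large $p$.
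In this paper we prove that, for every Weyl module $\Delta(\la)$ and every prime $p$,
\begin{equation}\label{intro}
\sum_{i\ge0}t^i\ch H_i\big(U_1,\Delta(\la)\big)
=\frac{\sum_{w\in W}\sigma_w(e^\la)}{\prod_{\al>0}(1-e^{-p\al})}
\end{equation}
(see Theorem~\ref{main}). Bad primes are allowed. The operators $\sigma_w$ are
given explicitly by \eqref{sigma}. They are a form of the action introduced by
Chinta and Gunnells \cite{CG}, which computes Whittaker functions on metaplectic
groups \cite{CO,Mc} (see Remark~\ref{rem:CG}).

The proof realizes the straightening relations of the Fock space \cite{KMS,LRS} in
the derived category of $G$-modules. This gives a homological Pieri rule, whose
numerical form in type $A$ is the ribbon rule of \cite{LLT}. The Pieri rule forces
a parity vanishing, and parity turns Bott's theorem for $SL_2$ into functional
equations for the left side of \eqref{intro}. Combinatorial relations between Fock
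spaces and metaplectic Whittaker functions were found in \cite{BBBG,BP}. Our
results concern restricted homology; we do not determine the ordinary Lie algebra
homology of $\mf u$.

Section~\ref{sec:pre} fixes notation and recalls facts on induction.
Section~\ref{sec:data} treats the straightening of weights and proves the Pieri
rule. The homology formula, together with a version for parabolic subgroups, is
proved in Section~\ref{sec:main}. In Section~\ref{sec:app} it is applied to the
unitarizable highest weights of type $A$ considered in \cite{HLT}.

Throughout, $k$ is an algebraically closed field of characteristic $p>0$. Modules
are rational and finite-dimensional, and a character of a group also denotes the
corresponding one-dimensional module. The transpose of a partition $\eta$ is
$\eta'$. Our general reference is \cite{J}.

\section{Preliminaries}\label{sec:pre}

\subsection{Reductive groups}
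Let $G$ be a connected reductive group over $k$, split over $\mathbb F_p$, with
maximal torus $T$, character group $X$, roots $\Phi$, simple roots $\Pi$ and Weyl
group $W$. Let $B=TU$ be the Borel subgroup of the \emph{negative} roots. We write
$H_r$ for the $r$-th Frobenius kernel of a group $H$ and $M^{(1)}$ for the
Frobenius twist of a module $M$. Put
\[
w\cdot\mu=w(\mu+\rho)-\rho,\qquad m_\al(\mu)=\pair{\mu+\rho}{\al}.
\]
The Weyl and induced modules of highest weight $\la$ are $\Delta(\la)$ and
$\nabla(\la)$. The letter $P$ denotes a parabolic subgroup containing $B$, with
Levi factor $L\supseteq T$ and simple roots $\Pi_P$. The modules $\Delta_L(\eta)$
and $\nabla_L(\eta)$ are also regarded as $P$-modules. If $\Pi_P=\{\al\}$, we
replace a subscript $P$ or $L$ by $\al$.

\subsection{The operators $\sigma_\al$}
Let $R=\Z[X][[t]]$ and $R'=\Z[pX][[t]]$. For dominant $\la$ set
\[
\HH_\la=\sum_{i\ge0}t^i\ch H_i\big(U_1,\Delta(\la)\big)\in R,\qquad
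D=\prod_{\al>0}(1-e^{-p\al})=\sum_{w\in W}(-1)^{\ell(w)}e^{p(w\cdot0)}.
\]
For $\al\in\Pi$ and $\mu\in X$, let $r\in\{0,\dots,p-1\}$ be the residue of
$-m_\al(\mu)$ modulo $p$. Define a $\Z[[t]]$-linear operator $\sigma_\al$ on $R$ by
\begin{equation}\label{sigma}
\sigma_\al(e^\mu)=
\begin{cases}
-e^{s_\al\cdot\mu},&\text{if } r=0;\\[4pt]
e^{s_\al\cdot\mu}\,\dfrac{t(1-e^{-p\al})-(1-t^2)e^{-r\al}}{1-t^2e^{-p\al}},
&\text{if } r\ne0.
\end{cases}
\end{equation}
It satisfies $\sigma_\al(ag)=s_\al(a)\sigma_\al(g)$ for $a\in R'$ and $g\in R$.

The series $e^{-\la}\HH_\la$ and $e^{-\la}\sigma_\al(e^\la)$ depend only on $\Phi$
and on the pairings of $\la$ with the coroots. By the K\"unneth formula, it
suffices to prove \eqref{intro} for one group of each irreducible type. From now on
we therefore assume that \emph{the derived group of $G$ is almost simple and simply
connected, and $X/\Z\Phi$ is torsion free}. Such a group is
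$(G_{\rm sc}\times T_{\rm sc})/Z(G_{\rm sc})$. In type $A$ we may take $GL_N$, and
in types $E_8$, $F_4$, $G_2$ we take the simple group. We choose $\rho$ and the
fundamental weights $\omega_\al$ in $X$.

\subsection{Induction and Frobenius kernels}
Write $I_P$ for the derived functor of $\Ind_B^P$. Then $I_P\mu=\nabla_L(\mu)$ for
$L$-dominant $\mu$. For $\al\in\Pi_P$ we have, by \cite[II.5.2--5.4],
\begin{equation}\label{bott}
I_P\mu=0\ \text{ if } m_\al(\mu)=0,\qquad
I_P(s_\al\cdot\mu)\cong (I_P\mu)[-1]\ \text{ if } 0<m_\al(\mu)<p.
\end{equation}
The following lemma is standard.

\begin{lem}\label{filt}
A bounded complex $N$ of $L$-modules is, in the derived category, an iterated
extension of objects $\nabla_L(\eta)[-i]$, each occurring
$\dim\Ext^i_L(\Delta_L(\eta),N)$ times.
\end{lem}

\begin{proof}
Let $\eta$ be a maximal weight of $H^*(N)$. Then
$\Ext^i_L(\Delta_L(\eta),N)=H^i(N)_\eta$, and there is a morphism
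$N\to\bigoplus_iH^i(N)_\eta\otimes\nabla_L(\eta)[-i]$ which is bijective on the
$\eta$-weight spaces of cohomology. Its fibre has the same $\Ext$ groups from
$\Delta_L(\eta_1)$ as $N$ for $\eta_1\ne\eta$. Use induction on the saturated set
generated by the weights of $H^*(N)$.
\end{proof}

Fix a dominant weight $\la$. For $\mu\in X$ define $P/P_1$-modules and their series
\[
E_P^i(\mu)=\Ext^i_{P_1}\big(\Delta(\la),I_P\mu\big),\qquad
e_P(\mu)=\sum_it^i\ch E^i_P(\mu)\in R'.
\]
If $\gamma$ is a character of $P$, then
$E^i_P(\mu+p\gamma)=E^i_P(\mu)\otimes p\gamma$. Write
$\HH_\la=\sum_\eta q_\eta(t)e^\eta$. Since
$E_B^i(\mu)=(H_i(U_1,\Delta(\la))^*\otimes\mu)^{T_1}$, we have
\begin{equation}\label{eB}
e_B(\mu)=\sum_{\gamma\in X}q_{\mu-p\gamma}(t)\,e^{p\gamma}.
\end{equation}
For parabolic subgroups $P\subseteq Q$ there is a spectral sequence
\cite[I.6.12, II.12.2]{J}
\begin{equation}\label{ss}
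R^a\Ind_{P/P_1}^{Q/Q_1}E^b_P(\mu)\Longrightarrow E_Q^{a+b}(\mu).
\end{equation}
Let $\partial_P$ be the $\Z[[t]]$-linear operator on $R'$ sending $e^{p\gamma}$ to
the Frobenius twist of the Weyl character of $L$ with parameter $\gamma$. It is
linear over the $W_L$-invariants, $\partial_Q\partial_P=\partial_Q$, and the Euler
characteristic of $R^*\Ind_{P/P_1}^{Q/Q_1}M$ is $\partial_Q\ch M$. With
$z=e^{-p\al}$ we have $\partial_\al a=(a-z\,s_\al a)/(1-z)$.

\begin{lem}\label{serre}
Fix $P\subseteq Q$, $\mu$ and $i$. Let $\gamma$ be a character of $P$ with
$\pair\gamma\al$ sufficiently large for all $\al\in\Pi_Q\setminus\Pi_P$. Then
$e_Q(\mu+p\gamma)\equiv\partial_Qe_P(\mu+p\gamma)$ modulo $t^{i+1}$, and
$E^i_Q(\mu+p\gamma)\neq0$ if $E_P^i(\mu)\ne0$.
\end{lem}

\begin{proof}
By the multigraded form of Serre's theorem, the bundles attached to
$E_P^b(\mu)\otimes p\gamma$, $b\le i$, are globally generated and have no higher
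cohomology. Apply \eqref{ss}.
\end{proof}

\section{Straightening of weights}\label{sec:data}
In this section we decompose $\nabla_L(\nu)\otimes V^{(1)}$ in the sense of
Lemma~\ref{filt} for certain small modules $V$.

\subsection{Parity and tame weights}
The next lemma provides a substitute for the length modulo $2$ at singular weights.

\begin{lem}\label{eps}
There is a function $\ep\colon X\to\Z/2$, constant on cosets of $pX$, such that
$\ep(s_\al\cdot\mu)=\ep(\mu)+1$ whenever $\al\in\Pi$ and $p\nmid m_\al(\mu)$.
\end{lem}

\begin{proof}
We treat one $W$-orbit in $X/pX$ at a time. Let $\xi\in X$ represent it, and let
$\Phi_\xi$ be the root subsystem $\{\al\mid\pair\xi\al\in p\Z\}$. If
$w\xi-\xi\in pX$, then $w\xi-\xi\in pX\cap\Z\Phi=p\Z\Phi$. Stabilizers in
$W\ltimes p\Z\Phi$ are generated by reflections, so $w\in W(\Phi_\xi)$.

Let $\pi\in S(X\otimes\mathbb Q)$ be the product of the positive roots outside
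$\Phi_\xi$. It is a quotient of two $W(\Phi_\xi)$-anti-invariants, hence is
invariant. For $\mu+\rho\in w\xi+pX$ we may therefore define $(-1)^{\ep(\mu)}$ as
the ratio of $w\pi$ to the product of the positive roots outside $w\Phi_\xi$. If
$p\nmid m_\al(\mu)$, then $\al$ is a factor of this product, and it is the only
factor made negative by $s_\al$.
\end{proof}

We fix any function $\ep$ with these properties.

\begin{definition}
A map $\mu\mapsto[\mu]$ from $X$ to a $\Z[t]$-module is a \emph{straightening
function} for $P$ if, for all $\al\in\Pi_P$ and with $m=m_\al(\mu)$,
\begin{align}
[\mu]&=0\quad(m=0),&[s_\al\cdot\mu]&=t[\mu]\quad(0<m<p),\label{S1}\\
[\mu-p\al]&=-[\mu]\quad(m=p),&
[\mu-p\al]&=t[\mu+(p-m)\al]+(t^2-1)[\mu]\quad(0<m<p).\label{S2}
\end{align}
A weight $\mu$ is \emph{tame} if $m_\al(\mu)>-p$ for all positive roots $\al$ of $L$.
\end{definition}

\begin{lem}\label{tame}
Let $\mu$ be tame. Either $I_P\mu=0$ and $[\mu]=0$, or
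\[
I_P\mu\cong\nabla_L(\eta)[-j]\quad\text{and}\quad[\mu]=t^j[\eta],
\]
for all straightening functions. Here $\eta\in W_L\cdot\mu$ is $L$-dominant,
$j\equiv\ep(\mu)+\ep(\eta)$, and $j>0$ unless $\mu=\eta$.
\end{lem}

\begin{proof}
If $\mu$ is not $L$-dominant, then $-p<m_\al(\mu)\le0$ for some $\al\in\Pi_P$. In
case of equality the first alternative holds. Otherwise $s_\al\cdot\mu$ is tame, and
fewer of the numbers $m_\beta$, $\beta>0$, are negative on it. Conclude by
\eqref{bott}, \eqref{S1} and induction.
\end{proof}

\subsection{The types $E_8$, $F_4$ and $G_2$}\label{sec:exc}
These types have no nonzero minuscule weight, and they require three further
lemmas. In this subsection $G$ is of one of these types, $\theta$ is the dominant
short root, and $V$ is the indecomposable tilting module of highest weight
$\theta$. Its nonzero weights are the short roots, each of multiplicity one. Our
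use of $V$ parallels the use of the quasi-minuscule weight in \cite{NP}.

Let $V(n)$ be the sum of the weight spaces of height $-n$. Let
$f=\sum_{\beta\in\Pi}f_\beta$, where $f_\beta$ is the Chevalley generator of weight
$-\beta$.

\begin{lem}\label{onto}
The map $f\colon V(n)\to V(n+1)$ is surjective for $0\le n<p$.
\end{lem}

\begin{proof}
For $n=0$ we may replace $V$ by its quotient $\nabla(\theta)$. A vector of weight
zero killed by $f$ is killed by all divided powers of all $f_\beta$. It is then
$U$-invariant, hence zero. The spaces of heights $0$ and $-1$ in $\nabla(\theta)$
have the same dimension, so $f$ is surjective.

Let $n\ge1$. If $\al$ and $\al+\beta$ are positive short roots, then $f_\beta$ maps
$V_{-\al}$ onto $V_{-\al-\beta}$. This settles the cases with $\dim V(n+1)\le1$, in
particular $G_2$. For $F_4$ the short roots of heights $1,\dots,4$ are
\[
\{0010,0001\},\quad\{0110,0011\},\quad\{1110,0111\},\quad\{0121,1111\},
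\]
and each greater height occurs at most once. Each of $0110$, $1110$, $0121$ is
reached from only one root of the preceding set, so the three matrices are
triangular and invertible.

For $E_8$ we have $V=\operatorname{Lie}G$. For any root system in good
characteristic, $\operatorname{ad}f$ maps height $-n$ onto height $-n-1$ when
$n\ge1$ \cite[\S2]{Sp}. This settles $p>5$. For $p=2,3,5$, delete the end node of
the arm of the Dynkin diagram having $p-1$ nodes. The resulting Levi subgroup has
type $A_7$, $D_7$, $E_7$ respectively, and $p$ is good for it. Thus $f$ is
surjective modulo the ideal of $\mf u$ spanned by the roots outside the Levi
subgroup. In heights $-1,\dots,-p$ this ideal is one-dimensional, being given by the
chain from the deleted node to the branch node, and $f$ is surjective on it as well.
\end{proof}

For $\beta\in\Pi$ let $u_\beta\colon U\to\mathbb G_a$ be the coordinate of the root
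$-\beta$. The homomorphism $u_\beta^p$ defines $y_\beta\in\Ext^1_B(k,-p\beta)$. The
pull-back along $u_\beta$ of the Witt vector extension
$\mathbb G_a\to W_2\to\mathbb G_a$ defines $x_\beta\in\Ext^2_B(k,-p\beta)$. The
classes $x_\beta$ are central for the cup product. For $\al=\sum n_\beta\beta$ put
$x^\al=\prod x_\beta^{n_\beta}$.

\begin{lem}\label{rel}
After a change of signs of the $x_\beta$, the class $c_\al=y_\beta x^{\al-\beta}$ is
independent of the simple root $\beta$ in the support of $\al$, for every positive
root $\al$.
\end{lem}

\begin{proof}
The $W_2(k)$-points of the integral form of $U$ form a $T$-equivariant extension of
algebraic groups of $U$ by $\mf u^{(1)}$. Its class in $H^2(B,\mf u^{(1)})$ projects
to $x_\beta$ for every $\beta$. Let $\beta,\delta$ be adjacent, and let $M$ be the
quotient of $\mf u$ with weights $-\beta$, $-\delta$, $-\beta-\delta$. Then
$(x_\beta,x_\delta)$ lifts to $H^2(B,M^{(1)})$, so its image under the connecting
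map is zero. The structure constant of $[f_\beta,f_\delta]$ is $\pm1$, so this reads
$y_\delta x_\beta=\pm y_\beta x_\delta$. The Dynkin diagram is a tree, so all these
signs can be made positive. The lemma follows because the support of a root is
connected.
\end{proof}

\begin{lem}\label{rankone}
Let $\beta\in\Pi$, $0<m_\beta(\mu)<p$, $\pair\gamma\beta=1$ and
$c\in\Ext^n_B(k,p\gamma)$. Let $N$ be a $G$-module. If multiplication by $c$ is
nonzero on $\Ext^*_B(N,s_\beta\cdot\mu)$, then multiplication by $x_\beta c$ is
nonzero on $\Ext^*_B(N,\mu)$.
\end{lem}

\begin{proof}
Let $\Pi_P=\{\beta\}$, and put $b=m_\beta(\mu)$, $M=\nabla_\beta(\mu)$,
$M'=\nabla_\beta(s_\beta\cdot\mu+p\gamma)$ and $Z=\nabla_\beta(p\gamma)$. Apply
$I_\beta$ to
\[
c\colon s_\beta\cdot\mu\to(s_\beta\cdot\mu+p\gamma)[n]\quad\text{and}\quad
x_\beta c\colon\mu\to(\mu+p\gamma-p\beta)[n+2].
\]
By \eqref{bott} we obtain, up to shift, two morphisms $M\to M'[n+1]$. It suffices to
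show that the first is a scalar multiple of the second. By adjunction, $c$ factors
through a morphism $\tilde c\colon k\to Z[n]$ over $P$. By the tensor identity, the
two morphisms are $1\otimes\tilde c$ followed by classes
$\varphi_1,\varphi_2\in\Ext^1_P(M\otimes Z,M')$. Here $\varphi_2$ is the
multiplication $M\otimes Z\to\nabla_\beta(\mu+p\gamma)$ followed by
$I_\beta(x_\beta)$.

All weights involved are congruent modulo $\Z\beta$, so this $\Ext$ group can be
computed over $L$. The highest weights in a good filtration of $M\otimes Z$ have
$m_\beta=p+b-2j$ with $0\le j<b$, while that of $M'$ has $m_\beta=p-b$. Only $j=0$
is linked to $M'$. Hence the group equals $\Ext^1_L(\nabla_\beta(\mu+p\gamma),M')$.
For $SL_2$ this is $\Ext^1(\nabla(p+b-1),\nabla(p-b-1))$, which is one-dimensional
because $\nabla(p+b-1)$ has length two with head $\nabla(p-b-1)=\Delta(p-b-1)$.

It remains to show $\varphi_2\neq0$, that is, that $x_\beta$ does not annihilate the
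evaluation map $\nabla_\beta(\mu+p\gamma)\to\mu+p\gamma$. Restrict to the algebra
$k[f_\beta]/(f_\beta^p)$, on which $x_\beta$ becomes the periodicity class. The
module $S^{p+b-1}(k^2)$ is the sum of a free module and the Jordan block of size $b$
generated by the highest weight vector. Evaluation is nonzero on this block, so it
does not factor through a free module. It is therefore not annihilated by $x_\beta$.
\end{proof}

\subsection{The Pieri rule}
Now $G$ has any type. Call an $L$-module \emph{basic} if it is $\nabla_L(\omega)$
with $\pair\omega\al\le1$ for all positive roots $\al$ of $L$, or if $L=G$ and it is
the module $V$ of Section~\ref{sec:exc}. Basic modules are tilting.

\begin{prop}\label{pieri}
Let $V$ be a basic $L$-module. For $L$-dominant $\nu,\eta$ put
\[
n_{\nu\eta}(t)=\sum_it^i\dim\Ext^i_L\big(\Delta_L(\eta),\nabla_L(\nu)\otimes V^{(1)}\big).
\]
\begin{itemize}
\item[i.] Only powers $t^i$ with $i\equiv\ep(\nu)+\ep(\eta)$ occur in $n_{\nu\eta}$.
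\item[ii.] $\sum_\omega\dim V_\omega\,[\nu+p\omega]=\sum_\eta n_{\nu\eta}(t)[\eta]$ for
every straightening function.
\item[iii.] If $\eta\ne\nu$, then $n_{\nu\eta}(0)$ is the multiplicity of the weight
$\eta-\nu$ in $V^{(1)}$.
\end{itemize}
\end{prop}

\begin{proof}
The module $\nabla_L(\nu)\otimes V^{(1)}=I_P(\nu\otimes V^{(1)})$ is an iterated
extension of the objects $I_P(\nu+p\omega)$, where $\omega$ runs over the weights of
$V$. In the minuscule case every $\nu+p\omega$ is tame. By Lemma~\ref{tame}, all
contributions to $\Ext^*_L(\Delta_L(\eta),-)$ have the parity $\ep(\nu)+\ep(\eta)$.
So none of them cancel, and the three assertions follow.

Let now $V$ be as in Section~\ref{sec:exc}, and write $I=I_G$. A short root pairs to
$0$ or $\pm1$ with every coroot not proportional to it. Hence $\nu+p\omega$ is tame
unless $\omega=-\al$ with $\al$ in the set
\[
\mathcal A=\{\al>0\text{ short}\mid m_\al(\nu)\le p\}.
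\]
Roots in $\mathcal A$ have height at most $p$. For a root $\omega$ we have
\begin{equation}\label{norm}
|\nu+\rho+p\omega|^2-|\nu+\rho|^2=p|\omega|^2\big(p+m_\omega(\nu)\big).
\end{equation}
Thus the tame weights with $\omega\neq0$ do not contribute to $\eta=\nu$.

\emph{Step 1.} Let $\al\in\mathcal A$ have height $h$, and put $a=m_\al(\nu)$. Set
$\al_0=\al$ and $\nu_0=\nu$. For $1\le j<h$ choose $\beta_j\in\Pi$ with
$\langle\al_{j-1},\beta_j^\vee\rangle=1$, and set $\al_j=\al_{j-1}-\beta_j$ and
$\nu_j=s_{\beta_j}\cdot\nu_{j-1}$. Then $\delta=\al_{h-1}$ is simple, and
$\mu=\nu_{h-1}$ has $m_\delta(\mu)=a$. The word
$s_{\beta_1}\cdots s_{\beta_{h-1}}s_\delta s_{\beta_{h-1}}\cdots s_{\beta_1}$ for
$s_\al$ is reduced. So for $\gamma=s_{\beta_1}\cdots s_{\beta_{j-1}}\beta_j$, both
$\gamma^\vee$ and $-s_\al\gamma^\vee=\al^\vee-\gamma^\vee$ are positive coroots. Hence
\[
0<m_{\beta_j}(\nu_{j-1})=m_\gamma(\nu)<a\le p .
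\]
By \eqref{bott}, we get $I\mu\cong\nabla(\nu)[1-h]$ and
$I(\nu-p\al)\cong I(\mu-p\delta)[1-h]$.

Suppose $a<p$, and put $\mu^\sharp=s_\delta\cdot(\mu-p\delta)=\mu+(p-a)\delta$. By
induction on $j$, we have $m_\gamma(\nu_j-p\al_j)>-p$ for all positive roots
$\gamma\ne\al_j$. It follows that $\mu^\sharp$ is tame. Moreover
$\ep(\mu^\sharp)=\ep(\nu)+h$, and $\mu^\sharp\notin W\cdot\nu$ by \eqref{norm}. The
relations \eqref{S1} and \eqref{S2} give
\begin{equation}\label{formal}
[\nu-p\al]=
\begin{cases}
-t^{2h-2}[\nu],&\text{if } a=p;\\
t^h[\mu^\sharp]+(t^{2h}-t^{2h-2})[\nu],&\text{if } a<p.
\end{cases}
\end{equation}

\emph{Step 2.} The class $y_\delta$ is represented by
\[
0\to\mu-p\delta\to(\mu-p\omega_\delta)\otimes\nabla_\delta(\omega_\delta)^{(1)}\to\mu\to0.
\]
The functor $I_\delta$ kills the middle term if $a=p$. If $a<p$, then by
\eqref{bott} and Steinberg's tensor product theorem it sends the middle term to
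$S[-1]$, where $S$ is simple and
$0\to S\to\nabla_\delta(\mu^\sharp)\to\nabla_\delta(\mu)\to0$ is exact. Therefore
$I(\nu-p\al)\cong\nabla(\nu)[1-2h]$ if $a=p$, and for $a<p$ there are triangles
\[
\nabla(\nu)[1-2h]\to I(\nu-p\al)\to C,\qquad
\nabla(\nu)[-2h]\to C\to(I\mu^\sharp)[-h].
\]
For $\eta\ne\nu$, the only contribution of $\al$ comes from $(I\mu^\sharp)[-h]$. It
has the required parity and positive degree, and it agrees with \eqref{formal}. This
settles all $\eta\neq\nu$ as in the minuscule case.

\emph{Step 3.} Put $F^i(M)=\Ext^i_B(\Delta(\nu),\nu\otimes M^{(1)})$ for a
$B$-module $M$, and let $1$ generate $F^0(k)=F^*(k)$. For a short root $\omega$, the
group $F^*(\omega)$ vanishes unless $\omega=-\al$ with $\al\in\mathcal A$. In that
case, by Step~2, it is one-dimensional in degree $2h-1$, also in degree $2h$ if
$a<p$, and zero in all other degrees.

We claim that $F^{2h-1}(-\al)$ is spanned by $c_\al1$. In Step~2,
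$\Ext_B^*(\Delta(\nu),-)$ of the middle term vanishes outside degree $h+1$. So
$c_\delta=y_\delta$ is nonzero on $\Ext^{h-1}_B(\Delta(\nu),\mu)$. Apply
Lemma~\ref{rankone} with $(\beta,\mu,\gamma)=(\beta_j,\nu_{j-1},-\al_j)$. By
descending induction, $c_{\al_j}$ is nonzero on $\Ext^*_B(\Delta(\nu),\nu_j)$ for all
$j$. The case $j=0$ is the claim.

Filter $V$ by height. The resulting spectral sequence for $F^*(V)$ has first page
$\bigoplus_{n\ge0}F^*(V(n))$, where $F^*(V(n))$ lies in degrees $2n-1$ and $2n$. Its
first differential is $\sum_\beta f_\beta\otimes y_\beta$, in a basis of $V$ defined
over $\mathbb F_p$. For $v\in V(n)$ of weight $-\al$, Lemma~\ref{rel} shows that
\[
v\otimes x^\al1\longmapsto\sum_\beta f_\beta v\otimes c_{\al+\beta}1,
\]
the sum being over those $\beta$ with $f_\beta v\ne0$. By the claim and
Lemma~\ref{onto}, the map $F^{2n}(V(n))\to F^{2n+1}(V(n+1))$ is surjective. So the
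second page is even, and
\[
n_{\nu\nu}(t)=\dim V(0)+\sum_{\al\in\mathcal A,\ m_\al(\nu)<p}t^{2\operatorname{ht}\al}
-\sum_{\al\in\mathcal A}t^{2\operatorname{ht}\al-2}.
\]
This agrees with \eqref{formal}, which completes the proof.
\end{proof}

\section{Restricted $\mf u$-homology formulas for Weyl modules}\label{sec:main}
In this section we derive a parity vanishing from the Pieri rule and use it to
prove \eqref{intro}.

Let $\mathcal T$ be the class of direct summands of direct sums of tensor products
of basic $G$-modules. It consists of tilting modules \cite[II.4.21]{J} and is closed
under duals and tensor products. The next lemma adapts the familiar use of
Steinberg modules to kill cohomology.

\begin{lem}\label{test}
Let $M_0,\dots,M_i$ be $G$-modules with $M_i\ne0$. There is $Y\in\mathcal T$ such that
$(M_i\otimes Y)^G\ne0$ and $H^a(G,M_b\otimes Y)=0$ for all $a>0$ and $b\le i$.
\end{lem}

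\begin{proof}
There is a finite sum of basic modules whose weights generate $X$ and include, for
each root $\al$, a weight pairing to $1$ with $\al^\vee$. The kernel of this
representation meets $T$ trivially, and its Lie algebra contains no root space. So
the representation is faithful, and every simple $G$-module is a composition factor
of a member of $\mathcal T$.

Choose $Y_0\in\mathcal T$ such that $M_i\otimes Y_0$ has a trivial composition factor.
Choose $r\ge1$ with $|\pair\omega\al|<p^r$ for all $\al\in\Pi$ and all weights $\omega$
of the modules $M_b\otimes Y_0$. Some member of $\mathcal T$ has the Steinberg module
$\mathrm{St}_r$ as a composition factor. Its $\mathrm{St}_r$-isotypic part $S$ for
$G_r$ is a nonzero direct summand over $G$ \cite[II.10.4]{J}, so $S\in\mathcal T$.

Each $\nabla(\eta)$ in a good filtration of $S$ has $\eta\in(p^r-1)\rho+p^rX$. Hence
$\eta+\omega$ is dominant for all $\omega$ as above. By the tensor identity and
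Kempf's theorem, $N\otimes S$ has a good filtration for every subquotient $N$ of
any $M_b\otimes Y_0$. Since $S$ has a Weyl filtration, $\Ext^a_G(S,N\otimes S)=0$ for
$a>0$. Thus $\Hom_G(S,-\otimes S)$ is exact on these subquotients, and it is nonzero
on $k$. Take $Y=Y_0\otimes S\otimes S^*$.
\end{proof}

\begin{prop}\label{parity}
For $L$-dominant $\mu$, we have $E^i_P(\mu)=0$ unless $i\equiv\ep(\la)+\ep(\mu)$.
\end{prop}

\begin{proof}
By Lemma~\ref{serre} we may assume $P=G$. Let $Y\in\mathcal T$. Lemma~\ref{filt} and
Proposition~\ref{pieri}(i), applied to one tensor factor at a time, show that
$\Ext^i_G(\Delta(\la),\nabla(\mu)\otimes Y^{(1)})=0$ unless
$i\equiv\ep(\la)+\ep(\mu)$. Write $E_G^b(\mu)=M_b^{(1)}$, and consider the
Hochschild--Serre spectral sequence
\[
H^a(G,M_b\otimes Y)\Longrightarrow
\Ext_G^{a+b}\big(\Delta(\la),\nabla(\mu)\otimes Y^{(1)}\big).
\]
If $M_i\ne0$, choose $Y$ as in Lemma~\ref{test}. The abutment is then nonzero in
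degree $i$.
\end{proof}

\begin{prop}\label{funct}
The map $\mu\mapsto\partial_Pe_B(\mu)$ is a straightening function for $P$. Moreover,
$\sigma_\al(D\HH_\la)=D\HH_\la$ for all $\al\in\Pi$.
\end{prop}

\begin{proof}
Fix $\al\in\Pi$, and put $s=s_\al$, $z=e^{-p\al}$ and $[\mu]=\partial_\al e_B(\mu)$.
In rank one, \eqref{ss} gives exact sequences
\[
0\to R^1\Ind E_B^{i-1}(\mu)\to E^i_\al(\mu)\to\Ind E^i_B(\mu)\to0.
\]
Suppose $m_\al(\mu)>-p$. By Proposition~\ref{parity} and Lemma~\ref{tame}, both
$E^*_B(\mu)$ and $E^*_\al(\mu)$ have the parity $\ep(\la)+\ep(\mu)$. So the terms
$R^1\Ind$ vanish and $e_\al(\mu)=[\mu]$. Now \eqref{bott} gives \eqref{S1}.

The element $e^{p\omega_\al}(1+z)$ is $s$-invariant, and its product with $[\eta]$ is
$[\eta+p\omega_\al]+[\eta+p\omega_\al-p\al]$. Let $m=m_\al(\mu)$ and
$\eta=\mu-p\omega_\al$. By \eqref{S1} we have $[\eta]=0$ if $m=p$, and
$[\eta]=t[\eta+(p-m)\al]$ if $0<m<p$. Multiplying by this element and using
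\eqref{S1} again gives \eqref{S2}. Since $\partial_P=\partial_P\partial_\al$ for
$\al\in\Pi_P$, the first assertion follows.

As $D/(1-z)\in R'$ is $s$-invariant, it remains to show that $\sigma_\al$ fixes
$(1-z)\HH_\la$. Let a bar denote the involution $e^\eta\mapsto e^{-\eta}$. By
\eqref{eB}, the part of $\HH_\la$ supported on $\mu+pX$ is $ae^\mu$, where
$a=\overline{e_B(\mu)}$. We may choose $\mu$ in its coset with $0\le m_\al(\mu)<p$.

If $m_\al(\mu)=0$, then $[\mu]=0$ says $sa=za$. Hence $\sigma_\al$ fixes $(1-z)ae^\mu$.

Otherwise $s\cdot\mu\notin\mu+pX$ by Lemma~\ref{eps}. Put
$b=\overline{e_B(s\cdot\mu)}$. The relations \eqref{S1} for $\mu$ and for
$s\cdot\mu+p\omega_\al$ read
\[
zb-sb=t(za-sa),\qquad z(a-sa)=t(z^2b-sb).
\]
Solving for $a$ and $b$ gives
\begin{align*}
z(1-t^2z)\,a&=(1-t^2)z\,sa-t(1-z)\,sb,\\
z(1-t^2z)\,b&=(1-t^2)\,sb-t(1-z)\,sa.
\end{align*}
On the other hand, \eqref{sigma} gives
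\begin{align*}
(1-t^2z)\,\sigma_\al(e^\mu)&=t(1-z)e^{s\cdot\mu}-(1-t^2)ze^\mu,\\
(1-t^2z)\,\sigma_\al(e^{s\cdot\mu})&=t(1-z)e^\mu-(1-t^2)e^{s\cdot\mu}.
\end{align*}
Since $s(1-z)=-(1-z)/z$, these four identities show that $\sigma_\al$ fixes
$(1-z)(ae^\mu+be^{s\cdot\mu})$.
\end{proof}

The functional equations do not involve $\la$, so they cannot determine $\HH_\la$
alone. The missing condition comes from the case $P=G$ of the next result.

\begin{prop}\label{descent}
For every $P$ and every $L$-dominant $\mu$, we have $e_P(\mu)=\partial_Pe_B(\mu)$.
\end{prop}

\begin{proof}
We use induction on $|\Pi_P|$, the case $P=B$ being trivial. For $P\neq B$ there is a
basic $L$-module $V$ on which the derived group of $L$ acts nontrivially. By
Lemma~\ref{filt}, $\nabla_L(\nu)\otimes V^{(1)}$ is an iterated extension of shifts of
the $\nabla_L(\eta)$, with graded multiplicities $n_{\nu\eta}$. Apply
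$\Ext^*_{P_1}(\Delta(\la),-)$. All connecting maps vanish by
Propositions~\ref{pieri}(i) and~\ref{parity}, so
$\ch V^{(1)}\,e_P(\nu)=\sum_\eta n_{\nu\eta}e_P(\eta)$. By
Propositions~\ref{pieri}(ii) and~\ref{funct}, the same recursion holds for
$\partial_Pe_B$. Thus $d(\nu)=e_P(\nu)-\partial_Pe_B(\nu)$ satisfies
\begin{equation}\label{rec}
\ch V^{(1)}\,d(\nu)=\sum_\eta n_{\nu\eta}(t)\,d(\eta).
\end{equation}

Suppose $d\neq0$. Let $t^i$ be the lowest power occurring in any $d(\mu)$, let
$d_i(\mu)$ be its coefficient, and let $\mathcal S$ be the set of $L$-dominant $\mu$
with $d_i(\mu)\ne0$. We claim that the numbers $\pair\mu\al$, $\al\in\Pi_P$, are
bounded on $\mathcal S$. Otherwise, by passing to a subsequence, we find a parabolic
subgroup $P'\subsetneq P$ and weights $\mu_n=\mu_0+p\gamma_n$ in $\mathcal S$, where
$\gamma_n$ is a character of $P'$ and $\pair{\gamma_n}\al\to\infty$ for all
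$\al\in\Pi_P\setminus\Pi_{P'}$. For large $n$, Lemma~\ref{serre} and the induction
hypothesis give
\[
e_P(\mu_n)\equiv\partial_Pe_{P'}(\mu_n)=\partial_Pe_B(\mu_n)\pmod{t^{i+1}},
\]
which is a contradiction.

Choose $\mu\in\mathcal S$ with $\langle\mu,2\rho_L^\vee\rangle$ maximal. Let $\omega$ be
the lowest weight of $V$. Then $\nu=\mu-p\omega$ is $L$-dominant. By maximality,
$\mathcal S$ contains neither $\nu$ nor $\nu+p\omega'$ for any weight
$\omega'\neq\omega$ of $V$. By Proposition~\ref{pieri}(iii), the coefficient of $t^i$
in \eqref{rec} gives $d_i(\mu)=0$, again a contradiction.
\end{proof}

\begin{thm}\label{main}
Let $G$ be any connected reductive group in any characteristic $p>0$. The assignment
$s_\al\mapsto\sigma_\al$ extends to an action $w\mapsto\sigma_w$ of $W$ on $R$, and for
every dominant weight $\la$ we have
\[
\sum_{i\ge0}t^i\ch H_i\big(U_1,\Delta(\la)\big)
=\frac{\sum_{w\in W}\sigma_w(e^\la)}{\prod_{\al>0}(1-e^{-p\al})}.
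\]
\end{thm}

\begin{proof}
We may assume that $G$ is as in Section~\ref{sec:pre}.

\emph{Step 1: the only dominant term of $D\HH_\la$ is $e^\la$.} For dominant $\nu$,
the coefficient of $e^\nu$ in $D\HH_\la$ is
$b_{\la\nu}=\sum_w(-1)^{\ell(w)}q_{\nu-p(w\cdot0)}$. By \eqref{eB} and
Proposition~\ref{descent}, this is the coefficient of the trivial character when
$e_G(\nu)$ is expanded in twisted Weyl characters. Put $\la^*=-w_0\la$. The module
\[
E^i_G(\nu)=H^i\big(G_1,\nabla(\la^*)\otimes\nabla(\nu)\big)
\]
is unchanged when $(\la,\nu)$ is replaced by $(\nu^*,\la^*)$. Hence
$b_{\la\nu}=b_{\nu^*\la^*}$. The reduced bar complex shows that all weights of
$\HH_\la$ are $\le\la$ and that $q_\la=1$. So $b_{\la\nu}\ne0$ implies both
$\nu\le\la$ and $\la^*\le\nu^*$. Therefore $b_{\la\nu}=\delta_{\la\nu}$.

\emph{Step 2: an element of $R$ fixed by all $\sigma_\al$ is determined by its dominant
terms.} Let $X_1$ be a set of representatives $\mu$ of $X/pX$ with
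$0\le\pair\mu\al<p$ for all $\al\in\Pi$. For $\mu\in X_1$, the weight $\mu+p\gamma$ is
dominant if and only if $\gamma$ is, and \eqref{sigma} gives
\[
\sigma_\al(e^{\mu+p\gamma})\equiv-e^{\mu+p(s_\al\cdot\gamma)}\pmod t.
\]
In a nonzero fixed element, the coefficient of the lowest power of $t$ is therefore
alternating in $\gamma$ for the dot action. Hence it has a dominant term.

\emph{Step 3: the action of $W$.} For $\mu\in X_1$, Step~1 and the argument of Step~2
give $D\HH_\mu\equiv De^\mu$ modulo $t$. The $e^\mu$, $\mu\in X_1$, form a basis of $R$
over the domain $R'$. So the $D\HH_\mu$ form a basis over its field of fractions. A
word in the $\sigma_\al$ with trivial image in $W$ is $R'$-linear, and it fixes every
$D\HH_\mu$ by Proposition~\ref{funct}. It is therefore the identity.

\emph{Step 4.} The sum $\sum_w\sigma_w(e^\la)$ is fixed by all $\sigma_\al$. By
\eqref{sigma} and induction on $\ell(w)$, each weight of $\sigma_w(e^\la)$ has the form
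$\eta=w\cdot\la-\gamma$, where $\gamma$ is a sum of positive roots made negative by
$w^{-1}$. If $\eta$ is dominant, then
\[
\la\le\la-w^{-1}\gamma=w^{-1}\cdot\eta\le\eta\le w\cdot\la,
\]
so $w=1$. Thus the only dominant term of the sum is $e^\la$. By Steps~1 and~2 and
Proposition~\ref{funct}, the sum equals $D\HH_\la$.
\end{proof}

\begin{rem}
Together with \eqref{eB} and Proposition~\ref{descent}, the theorem gives the
character of $\Ext^i_{P_1}(\Delta(\la),\nabla_L(\mu))$ for every parabolic subgroup $P$
and all $i$, $\la$, $\mu$.
\end{rem}

\begin{rem}\label{rem:CG}
Suppose that $p$ does not divide the ratio of the squared root lengths. Then
$-e^{p\al}\sigma_\al$ is the Chinta--Gunnells operator in the form of \cite[\S2]{CGP},
with $n=p$, $x^\mu=e^{-\mu}$, $v=t^2$ and $g_j=t^{-1}$ for $p\nmid j$. Hence
$\HH_\la\prod_{\al>0}(1-t^2e^{-p\al})$ is the expression in the Casselman--Shalika
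formula for a $p$-fold metaplectic cover, with these values in place of the Gauss
sums.
\end{rem}

\begin{rem}
For $0<m_\al(\mu)<p$, the operator $\sigma_\al$ fixes
$(e^\mu+te^{s_\al\cdot\mu})(1-z)/(1-t^2z)$, where $z=e^{-p\al}$. For $\la$ in the
lowest alcove, Steps~1 and~2 therefore give
\[
\HH_\la=\sum_{w\in W}t^{\ell(w)}e^{w\cdot\la}\Big/\prod_{\al>0}(1-t^2e^{-p\al}).
\]
This is the formula of \cite{FP,DNN}, and its numerator is Kostant's formula. As an
example outside that range, take $SL_3$ and $p=2$. With $x=e^{-\al_1}$ and
$y=e^{-\al_2}$ one finds
$\HH_0=(1-t^2xy)/\big((1-tx)(1-ty)(1-t^2x^2y^2)\big)$.
\end{rem}

\section{Homology formulas for unitarizable highest weights modulo $p$}\label{sec:app}
In this section $G=GL_N$ with $N=m+n$. Let $d\ge1$, and let $\la^-$, $\la^+$ be
partitions with at most $m$ and $n$ parts such that $(\la^-)'_1+(\la^+)'_1\le d$. Then
\[
(-d-\la^-_m,\dots,-d-\la_1^-,\la^+_1,\dots,\la^+_n)
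\]
is the highest weight of a unitarizable $\mf{gl}(m+n)$-module \cite{EHW,HLT}. Assume
that $c=p-d$ satisfies $c\ge\max\{1,\la^-_1+\la^+_1\}$. Modulo $p$, this weight is the
restricted weight
\[
\kappa=(c-\la^-_m,\dots,c-\la_1^-,\la^+_1,\dots,\la^+_n).
\]
We have $\kappa'_1-\kappa'_c\le d$, so $\kappa'$ lies in the lowest alcove of $GL_c$. Let
$\mathcal W$ be the set of elements $w$ of the affine Weyl group of $GL_c$ for which
$w\cdot\kappa'$ is a partition with parts at most $N$.

\begin{thm}\label{unitary}
The simple $GL_N$-module $L(\kappa)$ satisfies
\[
\sum_{i\ge0}t^i\ch H_i\big(U_1,L(\kappa)\big)
=\frac1D\sum_{w\in\mathcal W}t^{\ell(w)}\sum_{y\in S_N}\sigma_y\big(e^{(w\cdot\kappa')'}\big).
\]
\end{thm}

\begin{proof}
We first recall why $\Ext^i_G(L(\kappa),\nabla(\eta))$ is one-dimensional if
$\eta'=w\cdot\kappa'$ and $i=\ell(w)$ for some $w\in\mathcal W$, and is zero otherwise
(cf.\ \cite{MP,BNS}). This group equals $\Ext^i_G(\Delta(\eta),L(\kappa))$. It vanishes
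unless $\eta\le\kappa$, so we may assume that $\eta$ fits in the $N\times c$ rectangle. By
the Ringel duality afforded by $\Lambda(k^N\otimes k^c)$ \cite{Do,AdR}, its dimension is
the multiplicity of the tilting module of highest weight $\kappa'$ in the $i$-th term of
the minimal tilting resolution of the $GL_c$-module $\nabla(\eta')$.

The tilting modules with highest weights outside the lowest alcove form a tensor ideal
with semisimple quotient \cite{GM}. The multiplicity can be read off from the image of
the resolution in the homotopy category of this quotient. If $\xi$ lies on a wall, then
$\nabla(\xi)$ has image zero by linkage, and so do its translates. The wall-crossing
sequences \cite[II.7.19]{J} now show that $\nabla(w\cdot\xi)$ has image
$\nabla(\xi)[\ell(w)]$ when $\xi$ lies in the lowest alcove and $w\cdot\xi$ is dominant.
This proves the assertion.

By the dual of Lemma~\ref{filt}, $L(\kappa)$ is an iterated extension of the objects
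$\Delta((w\cdot\kappa')')[\ell(w)]$, $w\in\mathcal W$. It suffices to show that
\begin{equation}\label{par}
\ep\big((w\cdot\kappa')'\big)\equiv\ep(\kappa)+\ell(w).
\end{equation}
Indeed, Proposition~\ref{parity} then shows that all connecting maps for
$\Ext^*_{B_1}(-,\mu)$ vanish, and the result follows from Theorem~\ref{main}.

Let $\bar x\in\{0,\dots,p-1\}$ be the residue of an integer $x$. Take
$\rho=(N-1,\dots,0)$, and let $\ep(\mu)$ count the pairs $i<j$ with
$\overline{(\mu+\rho)_i}<\overline{(\mu+\rho)_j}$. This function has the properties in
Lemma~\ref{eps}. Call a pair of integers $x>y$ with $\bar x<\bar y$ an inversion. For
$\eta$ in the rectangle, the sets
\[
S=\{\eta_i+N-i\mid1\le i\le N\},\qquad S'=\{N-1+j-\eta'_j\mid1\le j\le c\}
\]
partition $K=\{0,\dots,N+c-1\}$ \cite[I.(1.7)]{M}, as for the dual pairs in \cite{HLT}.
Let $g(y)$ be the number of inversions in $K$ containing $y$. Then
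\[
\ep(\eta)\equiv\operatorname{inv}(S)
=\operatorname{inv}(S')+\operatorname{inv}(K)-\sum_{y\in S'}g(y).
\]
When $\eta'$ passes from $\kappa'$ to $w\cdot\kappa'$, the elements of $S'$ change by
multiples of $p$ with sum zero. Since $g(y+p)-g(y)=p-1-2\bar y$, the last sum keeps its
parity. The residues of the elements of $S'$ are distinct, and they are reordered by a
permutation of sign $(-1)^{\ell(w)}$. So $\operatorname{inv}(S')$ changes by $\ell(w)$
modulo $2$, and \eqref{par} follows.
\end{proof}

\end{document}
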